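\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,a4}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\agot}{\mathfrak{a}}
\newcommand{\kgot}{\mathfrak{k}}
\newcommand{\tgot}{\mathfrak{t}}
\newcommand{\ngot}{\mathfrak{n}}
\newcommand{\pgot}{\mathfrak{p}}
\newcommand{\ggot}{\mathfrak{g}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Kron}{\operatorname{Kron}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\eps}{\varepsilon}

\title[Kirwan polytopes in exponential dimension]{The Kirwan polytope of a representation of exponential dimension}
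\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the nearest point of the Kirwan polytope of an irreducible representation of a product of unitary groups, to precision $\eps$, in deterministic time polynomial in the size of the group, the degree of the representation and $1/\eps$. In particular, the pure one-body $N$-representability problem is solvable in polynomial time at inverse polynomial precision. We also prove a Carath\'eodory theorem for Kirwan polytopes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a connected compact Lie group acting unitarily on a finite-dimensional complex vector space $V$, and let $T\subset K$ be a maximal torus. We fix an invariant scalar product on $\pgot=i\kgot$, and we regard weights and roots as elements of $\agot=i\tgot$. The moment map of $\Pbb(V)$ is the map $\Phi:V\setminus\{0\}\to\pgot$ given by
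$$
\langle\Phi(v),X\rangle=\frac{\langle Xv,v\rangle}{\|v\|^2},\qquad X\in\pgot .
$$
If $\agot_{\geq0}$ is a Weyl chamber, the set
$$
\Delta(V):=\Phi(V\setminus\{0\})\cap\agot_{\geq0}
$$
is a convex polytope \cite{Kirwan-conv,Ness}, the Kirwan polytope of $V$. Its facets are parameterized by Ressayre's pairs \cite{Ressayre,VW,Paradan}.

In the examples coming from physics, $V$ is exponentially larger than $K$. The main one is $V=\bigwedge^N\Cbb^d$ with $K=U(d)$. Here $\Phi(v)$ is the one-body density matrix of a pure state of $N$ fermions, and deciding whether a point belongs to $\Delta(V)$ is the \emph{pure one-body $N$-representability problem}. For mixed states, the Pauli principle is the only constraint \cite{Coleman}. For pure states, further constraints were found by Borland and Dennis \cite{BD}, and Klyachko described all of them through Schubert calculus \cite{Klyachko,AK}. They have been listed only in small dimensions; see \cite{BDR} for recent computations.

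Several general algorithms avoid listing the facets. B\"urgisser, Christandl, Mulmuley and Walter placed the membership problem in $\NP\cap\coNP$ \cite{BCMW}. B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson solved it to precision $\eps$ with a randomized algorithm that is polynomial in $1/\eps$ \cite{BFG18,BFG19}. Do\u{g}an, Sakabe and Walter recently treated convex optimization on moment polytopes \cite{DSW}. All these bounds are polynomial \emph{in the dimension of $V$}, which is $\binom{d}{N}$ for fermions. To our knowledge, no bound polynomial in the number of particles was known. Our purpose is to remove the dimension of $V$ from the problem.

\medskip

Let us fix the class of representations. We take
\begin{equation}\label{eq:class}
K=U(d_1)\times\cdots\times U(d_p),\qquad V=V_{\lambda^1}\otimes\cdots\otimes V_{\lambda^p},
\end{equation}
where $\lambda^i$ is a partition with at most $d_i$ parts, and we put $d=\sum d_i$ and $N=\sum|\lambda^i|\geq1$. The space $\pgot$ carries the Frobenius norm. Let $v_\lambda\in V$ be a unit highest weight vector.

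\begin{defi}
a) A {\bf target} is a family $\xi=(\xi^1,\dots,\xi^p)\in\agot_{\geq0}$, where $\xi^i$ is a non-increasing list of $d_i$ non-negative numbers with sum $|\lambda^i|$. We denote by $\xi^*$ the point of $\Delta(V)$ nearest to $\xi$.

b) A {\bf presentation} of $v\in V$ is an expression $v=\sum_jc_j\,g_jv_\lambda$, where $c_j\in\Qbb[i]$ and each $g_j$ is a $p$-tuple of square matrices over $\Qbb[i]$.
\end{defi}

Here is our main result.

\begin{theo}\label{th:algo}
There is a deterministic algorithm which takes a representation {\rm(\ref{eq:class})}, a rational target $\xi$ and $\eps\in(0,1]$, runs in time polynomial in $d$, $N$, $1/\eps$ and the bit size of $\xi$, and returns:
\begin{enumerate}
\item a presentation of a vector $v\neq0$ such that $\|\Phi(v)-\xi^*\|\leq\eps$;
\item a linear inequality that holds on $\Delta(V)$, and that $\xi$ violates whenever $\dist(\xi,\Delta(V))>\eps$.
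\end{enumerate}
\end{theo}

Thus the pure one-body $N$-representability problem, with an inverse polynomial promise gap, is in $\mathsf{P}$. By contrast, the two-body problem is $\mathsf{QMA}$-hard \cite{LCV}.

Our second result is exact, and it holds for all $K$ and $V$. Let $B\subset K_\Cbb$ be the Borel subgroup attached to the negative roots.

\begin{theo}\label{th:cara}
Let $(e_j)$ be a basis of weight vectors of $V$. For every $\xi\in\Delta(V)$, there exist a set $I$ of indices and $b\in B$ such that the weights of the $e_j$, $j\in I$, are affinely independent and
$$
\Phi\Big(b\cdot\sum_{j\in I}e_j\Big)=\xi .
$$
In particular, $|I|\leq\dim T+1$.
\end{theo}

When $K$ is a torus, this is Carath\'eodory's theorem. For fermions, it says that the one-body density matrix of any pure state is that of a sum of at most $d$ Slater determinants, whatever the number of particles.

The two methods also give certificates for exact membership.

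\begin{theo}\label{th:exact}
Consider the representations $V=\bigotimes_{i=1}^p\bigwedge^{N_i}\Cbb^{d_i}$, with $d_i$ and $N_i$ given in unary, and rational targets $\xi$ given in binary. Deciding whether $\xi\in\Delta(V)$ is in $\coNP$. For distinguishable particles, that is, when all $N_i=1$, it is in $\NP\cap\coNP$.
\end{theo}

\begin{rem}
Theorem \ref{th:algo} is polynomial in $1/\eps$, not in $\log(1/\eps)$, and we have not tried to optimize its large exponent. We do not prove that exact membership is in $\mathsf{P}$, nor that it is in $\NP$ for fermions.
\end{rem}

The proof of Theorem \ref{th:algo} starts from \cite[\S3]{Paradan}. There, following Kirwan and Ness \cite{Kirwan,Ness}, a Ressayre's pair is obtained from a minimum of the square of the moment map. We make this construction quantitative, with estimates that do not involve $\dim V$. The point is that the inequality attached to a Ressayre's pair is violated by at most $\dim K_\Cbb/B$ weights of $V$. A search for such a pair, or for a direction of descent, therefore needs only a few extreme weights of $V$ at a time.

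The gradient flow of the square of the moment map was used for computations in \cite{WDGC,BFG19}, and leaving saddle points by second order steps is a standard idea in optimization \cite{NP}. Inner bounds for $\Delta(V)$ from doubly excited states were studied in \cite{MT}. The proof of Theorem \ref{th:cara} is independent of that of Theorem \ref{th:algo}. It runs a Rosenlicht-type elimination for the solvable group $B$ \cite{Rosenlicht} and uses the compactness of the fibers of the moment map.

\subsection*{Notations}
We write $\Delta=\Delta(V)$ and $\ggot=\kgot_\Cbb$, and we extend the scalar product of $\pgot$ to a Hermitian product on $\ggot$. We denote by $\ngot$ the sum of the \emph{negative} root spaces, by $B_u=\exp\ngot$ the unipotent radical of $B$, and we put $m=\dim\ngot$. For $\gamma\in\agot$, the space $V^{\gamma<c}$ is the sum of the eigenspaces of $\gamma$ with eigenvalue $<c$. The orthogonal projection onto a subspace $E$ is $\pi_E$. The constants implied by $O(\cdot)$ are absolute.

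\section{Ressayre's pairs and semi-stable points}

\subsection{Removable subspaces}

Our vectors $\gamma$ will only approximate normals to faces of $\Delta$, so we need a loose form of the notion of infinitesimal Ressayre's pair.

\begin{defi}
A $T$-stable subspace $E\subset V$ is {\bf removable} if there exists $x\in E^\perp$ such that $\pi_E(\ngot\cdot x)=E$.
\end{defi}

Suppose that $E=V^{\gamma<c}$, that $\gamma x=cx$, and that the part of $\ngot$ on which $\gamma$ is negative has the same dimension as $E$. Then, up to sign conventions, this is the condition that defines an infinitesimal Ressayre's pair on $\Pbb(V)$ in \cite{Paradan}. The next lemma is the classical argument of \cite{Ressayre,VW}.

\begin{lem}\label{lem:removable}
If $E$ is removable, then $\dim E\leq m$, and $\Delta$ is contained in the convex hull of the weights of $E^\perp$.
\end{lem}

\begin{proof}
The first assertion is clear. By Mumford's theorem \cite[Appendix]{Ness}, the points $\lambda/k$, where $\lambda$ is a highest weight of $S^kV$, are dense in $\Delta$. Let $h\in S^kV$ be a highest weight vector of weight $\lambda$. The non-zero polynomial $u\mapsto\langle u^{\otimes k},h\rangle$ is $B_u$-invariant, since the adjoint of any element of $\ngot$ kills $h$.

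The action map $B_u\times E^\perp\to V$ is a submersion at $(1,x)$, so its image has a non-empty interior. Hence our polynomial does not vanish identically on $E^\perp$. This forces $\lambda$ to be a weight of $S^k(E^\perp)$.
\end{proof}

\subsection{Semi-stable points}\label{sec:ss}

We fix $\xi\in\Delta$, and we let $\widehat B=\Cbb^*\times B$ act on $V$, the first factor acting by scalars. We say that $x\in V$ is \emph{semi-stable} if the closure of $\widehat Bx$ contains a vector $x'\neq0$ with $\Phi(x')=\xi$. Such an $x'$ is itself semi-stable. The semi-stable vectors form a non-empty $\widehat B$-stable set $V^{ss}$.

\begin{lem}\label{lem:ss}
\begin{enumerate}
\item The set $V^{ss}$ is Zariski open.
\item Let $X\subset V$ be closed and $\widehat B$-stable. Every continuous $\widehat B$-invariant function on $X\cap V^{ss}$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the compact K\"ahler manifold $M=\Pbb(V)\times K(-\xi)$, with moment map $\Phi_M([v],\eta)=\Phi(v)+\eta$. The group $B$ fixes the point $-\xi$, and $K_\Cbb=KB$. So $x\neq0$ is semi-stable if and only if the closure of $K_\Cbb([x],-\xi)$ meets $\Phi_M^{-1}(0)$.

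The set $M^{ss}$ of points with this property is open in the usual topology. Its complement is the finite union of the Kirwan--Ness strata of non-zero type $\beta$. Such a stratum lies in $K_\Cbb C_\beta^-$, where $C^-_\beta$ is a union of Bialynicki-Birula cells. Moreover, $K_\Cbb C_\beta^-$ does not meet $M^{ss}$, because $\langle\Phi_M(C_\beta),\beta\rangle=\|\beta\|^2>0$. For these facts, see \cite{Kirwan} and \cite[\S2.4, \S3.1]{Paradan}.

As $M$ is a projective variety and the action is algebraic, the sets $K_\Cbb C^-_\beta$ are constructible. Hence $M\setminus M^{ss}$ is constructible and closed, and so it is Zariski closed. This proves the first point.

By continuity, a function as in the second point takes the same value at $x$ and at $x'$. So it takes all its values on the set of unit vectors of $X\cap\Phi^{-1}(\xi)$, which is a compact subset of $X\cap V^{ss}$.
\end{proof}

\section{The square of the moment map}

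In this section, $K$ and $V$ are arbitrary. Let $R\geq1$ be such that
$$
\|Xu\|\leq R\|X\|\,\|u\|,\qquad\|[X,X']\|\leq R\|X\|\,\|X'\|
$$
for all $X,X'\in\ggot$ and $u\in V$. Then $\|\Phi\|\leq R$. For the representations (\ref{eq:class}), we can take $R=2N$.

We fix $\xi\in\agot_{\geq0}$ with $\|\xi\|\leq R$, and we study the function
$$
f(v)=\tfrac12\dist(\Phi(v),K\xi)^2,\qquad 0\leq f\leq2R^2 .
$$
Recall that the distance between two $K$-orbits in $\pgot$ equals the distance between their representatives in $\agot_{\geq0}$.

Let $0<\theta\leq1$, let $C_0$ be a sufficiently large absolute constant, and let $L\geq C_0R/\theta$. We put
$$
s=L^{-6},\qquad\delta=L^{-8},\qquad t=L^{-22},\qquad\tau=L^{-40}.
$$

\begin{prop}\label{prop:descent}
Let $v\in V$ be a unit vector, and let $\mu\in\agot_{\geq0}$ satisfy $\|\Phi(v)-\mu\|\leq\tau$. Define
$$
\gamma=\mu-\xi,\qquad c=\langle\gamma,\mu\rangle,\qquad E=V^{\gamma<c-\theta},\qquad x=v-\pi_Ev .
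$$
\begin{enumerate}
\item[a)] If $\|(\gamma-c)v\|\geq\delta$, then $f(e^{-t\gamma}v)\leq f(v)-2L^{-39}$.
\item[b)] If $\|(\gamma-c)v\|<\delta$, and if $w\in E$ is a unit vector orthogonal to $\ngot\cdot x$, then $f(v+sw)\leq f(v)-2L^{-39}$.
\item[c)] If no non-zero vector of $E$ is orthogonal to $\ngot\cdot x$, then $E$ is removable, the inequality $\langle\gamma,\eta\rangle\geq c-\theta$ holds for all $\eta\in\Delta$, and $\|\mu-\xi^*\|^2\leq2\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\|\gamma\|\leq3R$ and $\dist(\mu,K\xi)=\|\gamma\|$. Hence
\begin{equation}\label{eq:f}
f(v)=\tfrac12\|\gamma\|^2+O(R\tau)=\tfrac12\|\Phi(v)-\xi\|^2+O(R\tau).
\end{equation}

\medskip

\underline{Proof of a).} Let $v_r=e^{-r\gamma}v/\|e^{-r\gamma}v\|$ and $\varphi(r)=\frac12\|\Phi(v_r)-\xi\|^2$. We have $\dot v_r=-(\gamma-\langle\gamma v_r,v_r\rangle)v_r$, and $\gamma$ has operator norm at most $3R^2$ on $V$. So the first two derivatives of $\Phi(v_r)$ are $O(R^3)$ and $O(R^5)$, and $\varphi''=O(R^6)$.

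Since $\Phi(v)-\xi=\gamma+O(\tau)$ and $\langle(\gamma-c)v,v\rangle=O(R\tau)$, we get
$$
\varphi'(0)=-2\Big(\|(\gamma-c)v\|^2-\langle(\gamma-c)v,v\rangle^2\Big)+O(R^3\tau)\leq-\delta^2 .
$$
Therefore
$$
f(v_t)\leq\varphi(t)\leq\varphi(0)-t\delta^2+O(R^6t^2)\leq\varphi(0)-\tfrac12L^{-38},
$$
and we conclude with (\ref{eq:f}).

\medskip

\underline{Proof of b).} Let $v_-$ be the component of $v$ in $V^{\gamma<c-\theta/2}$. Our hypothesis gives
$$
\|\pi_Ev\|\leq\|v_-\|\leq\kappa:=2\delta/\theta .
$$
In particular, $|\langle v,w\rangle|\leq\kappa$.

We first study the linear form $\ell(X)=\langle Xv,w\rangle$ on $\ggot$. Let $\mathcal A$ be the set of positive roots $\alpha$ such that $\langle\alpha,\gamma\rangle<-\theta/2$. As $\mu$ is dominant, we have
\begin{equation}\label{eq:gap}
\langle\alpha,\xi\rangle=\langle\alpha,\mu\rangle-\langle\alpha,\gamma\rangle>\theta/2,\qquad\alpha\in\mathcal A .
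\end{equation}
Consider the orthogonal decomposition $\ggot=\ngot\oplus\ggot_1\oplus\ggot_2$. Here $\ggot_2$ is the sum of the root spaces of $\mathcal A$, and $\ggot_1$ is the sum of $\tgot_\Cbb$ and of the other positive root spaces.
\begin{itemize}
\item If $X\in\ngot$, then $\ell(X)=\langle X\pi_Ev,w\rangle$, by the choice of $w$.
\item If $X\in\ggot_1$, then $X$ lowers the eigenvalues of $\gamma$ by at most $\theta/2$. So $X(v-v_-)\in E^\perp$, and $\ell(X)=\langle Xv_-,w\rangle$.
\end{itemize}
Thus $\ell$ has norm $O(R\kappa)$ on $\ngot\oplus\ggot_1$. It follows that the element of $\pgot$ representing the real form $2\,{\rm Re}\,\ell$ is $D+O(R\kappa)$, where
$$
D=\sum_{\alpha\in\mathcal A}D_\alpha,\qquad D_\alpha\in\pgot\cap(\ggot_\alpha\oplus\ggot_{-\alpha}),\qquad\|D\|\leq2R .
$$
Expanding the definition of $\Phi$, we obtain
\begin{equation}\label{eq:phi}
\Phi(v+sw)=\mu+sD+s^2(\Phi(w)-\mu)+O(\tau+Rs\kappa+Rs^3).
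\end{equation}

We now cancel the term $sD$ by moving $\xi$ in its orbit. Thanks to (\ref{eq:gap}), there is $Z\in\kgot$, with components only along the roots $\pm\mathcal A$, such that $[Z,\xi]=D$ and $\|Z\|\leq4R/\theta$. The point $\xi_s=e^{s\,{\rm ad}Z}\xi\in K\xi$ satisfies
\begin{equation}\label{eq:xi}
\xi_s=\xi+sD+\tfrac{s^2}{2}[Z,D]+O(s^3R^5/\theta^2).
\end{equation}
The second order term has a favorable sign:
$$
\langle\gamma,[Z,D]\rangle=-\langle[Z,\gamma],D\rangle=-\sum_{\alpha\in\mathcal A}\frac{\langle\alpha,\gamma\rangle}{\langle\alpha,\xi\rangle}\|D_\alpha\|^2\geq0 .
$$
Put $Q=\Phi(w)-\mu-\frac12[Z,D]$. Then $\|Q\|=O(R^3/\theta)$, and since $w\in E$,
$$
\langle\gamma,Q\rangle\leq\langle\gamma w,w\rangle-c<-\theta .
$$
By (\ref{eq:phi}) and (\ref{eq:xi}), we have
$$
\Phi(v+sw)-\xi_s=\gamma+s^2Q+O(\tau+Rs\kappa+s^3R^5/\theta^2).
$$
Taking half the square of the norm and using (\ref{eq:f}), we find
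$$
f(v+sw)\leq f(v)-\theta s^2+O\big(R\tau+R^2s\delta/\theta+s^3R^6/\theta^2\big).
$$
Each of the three error terms is at most $\theta s^2/C_0^2$. So $f$ decreases by at least $\theta s^2/2\geq L^{-13}$.

\medskip

\underline{Proof of c).} The hypothesis says that $\pi_E(\ngot\cdot x)=E$, and $x\in E^\perp$. So $E$ is removable, and Lemma \ref{lem:removable} gives the inequality. At $\eta=\xi^*$, it reads
$$
\langle\mu-\xi,\xi^*-\mu\rangle\geq-\theta .
$$
On the other hand, $\mu$ is within $\tau$ of $\Delta$, and $\xi^*$ is the projection of $\xi$ on the convex set $\Delta$. Hence
$$
\langle\xi-\xi^*,\xi^*-\mu\rangle\geq-2R\tau .
$$
Adding the two inequalities gives $\|\mu-\xi^*\|^2\leq\theta+2R\tau\leq2\theta$.
\end{proof}

The function $f$ is $K$-invariant, so we can always rotate $v$ to bring $\Phi(v)$ into $\agot_{\geq0}$. Iterating a) and b), we then reach case c) after at most $R^2L^{39}$ steps. This bound involves neither $\dim V$ nor $\dim K$.

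\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{th:algo}}

We take $R=2N$, $\theta=\eps^2/8$, and $L=\lceil C_0R/\theta\rceil$. Let $q=4dL^{40}$. Rounding a dominant vector to the grid $q^{-1}\Zbb^d$ keeps it dominant and moves it by at most $\tau/4$. We round the target in this way. We still call the result $\xi$, and we call the original target $\xi_0$.

All vectors are stored as presentations. The exact operations that we perform on them are provided by Lemma \ref{lem:compute} in the Appendix. We start from $v=v_\lambda$, and we repeat the following round, in which Proposition \ref{prop:descent} is applied to $v/\|v\|$.

\begin{enumerate}
\item Compute $\Phi(v)$. By approximate diagonalization, for instance with Jacobi's method \cite{GVL}, find an approximation $\tilde k$ of some $k\in K$, and $\mu\in\agot_{\geq0}\cap q^{-1}\Zbb^d$, such that $\|\Phi(kv)-\mu\|\leq\tau/2$. Replace $v$ by $\tilde kv$. Define $\gamma$, $c$, $E$ and $x$ as in Proposition \ref{prop:descent}.
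\item If $\|(\gamma-c)v\|\geq\delta\|v\|$, apply to $v$ an approximation of $e^{-t\gamma}$, and start a new round.
\item Otherwise, compute linearly independent vectors $y_1,\dots,y_l\in E$ such that either $l\leq m$ and they form a basis of $E$, or $l=m+1$. In their span, solve the $m$ linear equations expressing that $w$ is orthogonal to $\ngot\cdot x$.
\item If there is a non-zero solution $w$, add to $v$ an approximation of $s\|v\|\,w/\|w\|$ in the span of the $y_j$, and start a new round.
\item If there is none, stop. Return $v$ and the inequality $\langle\gamma,\cdot\rangle\geq c-\theta$.
\end{enumerate}

Each approximation is chosen so that it changes $v$ by a relative error of at most $L^{-43}$. On the unit sphere, $\Phi$ is $O(R)$-Lipschitz and $f$ is $O(R^2)$-Lipschitz. So we have $\|\Phi(v)-\mu\|\leq\tau$ after step 1. Moreover, every round except the last lowers $f$ by at least $L^{-39}$. There are therefore at most $T_0=2R^2L^{39}+1$ rounds.

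\medskip

\underline{The output is correct.} In step 5, we cannot have $l=m+1$, since $m$ homogeneous equations in $m+1$ unknowns have a non-zero solution. So the $y_j$ span $E$, and we are in case c) of Proposition \ref{prop:descent}. The inequality holds on $\Delta$, and $\|\mu-\xi^*\|\leq\eps/2$. The projection on $\Delta$ is $1$-Lipschitz, so
$$
\|\Phi(v)-\xi_0^*\|\leq\eps/2+2\tau\leq\eps .
$$
If $\dist(\xi_0,\Delta)>\eps$, then $\|\gamma\|\geq\eps-2\tau$, and
$$
\langle\gamma,\xi_0\rangle\leq c-\|\gamma\|^2+3R\tau<c-\theta .
$$

\medskip

\underline{The data remain of polynomial size.} Since $V$ embeds in $(\Cbb^d)^{\otimes N}$, it is enough to approximate $k$ and $e^{-t\gamma}$ by dyadic matrices with $O(\log(dL))$ bits per entry. Multiplying by them leaves the number of terms of the presentation unchanged. It lengthens the entries of the $g_j$ by $O(\log(dL))$ bits, apart from a fixed denominator in each term.

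The vectors $y_j$ depend only on $\gamma$ and $c$. Their presentations have size polynomial in $d$ and $L$, whatever happened in earlier rounds. The same holds for their Gram matrix, which is positive definite. So its eigenvalues lie between $2^{-P}$ and $2^P$, with $P$ polynomial in $d$ and $L$. Each round changes $\|v\|$ by a factor between $1/2$ and $2$. Hence the coefficients in step 4 can be taken to be dyadic numbers with $O(P+T_0)$ bits.

Thus a round adds polynomially many terms of polynomial size, and it increases the size of each old term by an additive amount. The quantities $\Phi(v)$, $x$ and $w$ are used only within the round. The total running time is polynomial in $d$, $L$ and the bit size of $\xi_0$. \qed

\subsection{Proof of Theorem \ref{th:cara}}

We keep the notations of \S\ref{sec:ss}. Let $\widehat T=\Cbb^*\times T_\Cbb$, and let $\omega_j$ be the character by which $\widehat T$ acts on $e_j$. Linear independence of these characters amounts to affine independence of the weights of $T$.

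We number the basis $e_1,\dots,e_n$ so that the weights are non-increasing on some regular element of $\agot_{\geq0}$. Then $V_j={\rm span}(e_{j+1},\dots,e_n)$ is $\widehat B$-stable, and $B_u$ acts trivially on $V_j/V_{j+1}$.

For $j=0,\dots,n$, we construct a set $I_j\subset\{1,\dots,j\}$. We write
$$
A_j=\sum_{i\in I_j}e_i+V_j,\qquad T_j=\bigcap_{i\in I_j}\ker\omega_i\subset\widehat T,
$$
and we let $H_j\subset\widehat B$ be the stabilizer of the affine space $A_j$. We require the following properties:
\begin{enumerate}
\item[(i)] the characters $\omega_i$, $i\in I_j$, are linearly independent;
\item[(ii)] $H_j=T_j\ltimes U_j$, where $U_j=H_j\cap B_u$;
\item[(iii)] $A_j\cap V^{ss}\neq\emptyset$, and $\overline{\widehat BA_j}\cap V^{ss}\subset\widehat BA_j$.
\end{enumerate}
They hold for $I_0=\emptyset$.

Suppose that they hold for some $j<n$. The set $\widehat BA_j$ is the inverse image of an orbit in $V/V_j$, so
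\begin{equation}\label{eq:bundle}
\widehat BA_j\simeq\widehat B\times_{H_j}A_j .
\end{equation}
Let $z:A_j\to\Cbb$ be the coordinate along $e_{j+1}$. The group $H_j$ acts on the affine line $A_j/V_{j+1}$. In the coordinate $z$, the group $T_j$ acts linearly through $\omega_{j+1}$, and $U_j$ acts by translations. As $U_j$ is unipotent, it acts either transitively or trivially. We distinguish three cases.

\medskip

\emph{Case 1: $U_j$ acts transitively.} We take $I_{j+1}=I_j$, so that $A_{j+1}=\{z=0\}$. Then $\widehat BA_{j+1}=\widehat BA_j$, which gives (iii). Property (ii) holds because $T_j$ fixes the point $z=0$.

\medskip

\emph{Case 2: $U_j$ acts trivially, and $\{z=0\}$ meets $V^{ss}$.} We take again $I_{j+1}=I_j$. Then $H_{j+1}=H_j$. By (\ref{eq:bundle}), the set $\widehat BA_{j+1}$ is closed in $\widehat BA_j$, which gives (iii).

\medskip

\emph{Case 3: $U_j$ acts trivially, and $\{z=0\}$ does not meet $V^{ss}$.} We claim that $\omega_{j+1}$ is linearly independent of the $\omega_i$, $i\in I_j$.

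Otherwise, $\omega_{j+1}$ has finite order on $T_j$, so some power $z^a$, $a\geq1$, is $H_j$-invariant. By (\ref{eq:bundle}), it extends to a regular $\widehat B$-invariant function on $\widehat BA_j$. By (iii), this function is defined on all of $\overline{\widehat BA_j}\cap V^{ss}$, so it is bounded there by Lemma \ref{lem:ss}. But the same lemma shows that $A_j\cap V^{ss}$ is a non-empty Zariski open subset of $A_j$, on which the coordinate $z$ is unbounded. This proves the claim.

We take $I_{j+1}=I_j\cup\{j+1\}$, so that $A_{j+1}=\{z=1\}$ and $H_{j+1}=T_{j+1}\ltimes U_j$. By the claim, $T_j$ acts transitively on the non-zero values of $z$. So the complement of $\widehat BA_{j+1}$ in $\widehat BA_j$ is $\widehat B\{z=0\}$, which contains no semi-stable point. This gives (iii).

\medskip

At the last step, $A_n$ consists of the single vector $w=\sum_{i\in I_n}e_i$, and $w$ is semi-stable. So the closure of $\widehat Bw$ contains some $x'\neq0$ with $\Phi(x')=\xi$. This vector is semi-stable, hence it belongs to $\widehat Bw$ by (iii). As $\Phi$ is invariant under scalars, the theorem follows. \qed

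\section{Examples}

\subsection{Fermions}\label{sec:fermions}

Let $V=\bigwedge^N\Cbb^d$. The vectors $gv_\lambda$ are the Slater determinants $u_1\wedge\cdots\wedge u_N$. The weights of $V$ lie in an affine hyperplane of $\Rbb^d$, so at most $d$ of them are affinely independent. Theorems \ref{th:algo} and \ref{th:cara} give the following statement.

\begin{coro}
\begin{enumerate}
\item The distance from a list of occupation numbers to the set of those realized by pure states of $N$ fermions in $d$ orbitals can be computed within $\eps$ in time polynomial in $d$, $1/\eps$ and the bit size of the list. Within the same time, one finds a sum of Slater determinants that attains this distance within $\eps$.
\item Every one-body density matrix of a pure state is that of a sum of at most $d$ Slater determinants, all built from one basis of $\Cbb^d$, which need not be orthogonal.
\end{enumerate}
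\end{coro}

Theorem \ref{th:algo} also covers the variants considered in \cite{AK}. States of total spin $S$ correspond to the Young diagram with two columns of lengths $N/2\pm S$. Mixed states with a prescribed spectrum of rank $r$ are obtained by adding a factor $\Cbb^r$, and the running time is then also polynomial in $r$.

\subsection{Certificates of non-membership}

We prove the first part of Theorem \ref{th:exact}. The space $V=\bigotimes\bigwedge^{N_i}\Cbb^{d_i}$ has its standard orthonormal basis. The weights are distinct and have entries in $\{0,1\}$. Every elementary matrix sends a basis vector to zero or, up to sign, to a basis vector.

Let $\xi\notin\Delta$ be a target, and let $0<\theta<\dist(\xi,\Delta)^2$ with $\theta\leq1$. We iterate Proposition \ref{prop:descent} in exact arithmetic, with $\mu=\Phi(v)$. At the end, we have
$$
\langle\gamma,\xi\rangle=c-\|\gamma\|^2<c-\theta .
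$$
So there is a removable subspace $E$ such that $\xi$ is not in the convex hull of the weights of $E^\perp$. The certificate consists of three items.

\begin{itemize}
\item The list of the basis vectors that span $E$. There are at most $m\leq d^2$ of them.
\item A vector $x\in E^\perp$ with $\pi_E(\ngot\cdot x)=E$. This condition involves at most $m^2$ coordinates of $x$, and it is ensured by the non-vanishing of a minor of degree at most $m$. So we can take these coordinates in $\{0,\dots,m\}$ and the others equal to zero.
\item A rational pair $(\gamma',c')$ such that $\langle\gamma',\xi\rangle\leq c'-1$, and $\langle\gamma',\omega\rangle\geq c'$ for every weight $\omega$ of $E^\perp$. This is a feasible linear system in $d+1$ unknowns, each inequality of which has polynomial size. So it has a solution of polynomial size \cite[Ch.~10]{Schrijver}.
\end{itemize}

The second item is checked by linear algebra. For the third one, we list the weights with $\langle\gamma',\omega\rangle<c'$, and we reject as soon as one of them is not a weight of $E$. The list is produced by choosing the entries of $\omega$ one at a time. A partial choice can be completed if and only if its cheapest completion, found by sorting, has value $<c'$. So each new weight costs polynomial time, and at most $m+1$ are produced.

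By Lemma \ref{lem:removable}, an accepted certificate proves that $\xi\notin\Delta$.

\subsection{Distinguishable particles}

Let $V=\Cbb^{d_1}\otimes\cdots\otimes\Cbb^{d_p}$. We denote by $\Kron(a,b,c)$ the Kirwan polytope of $\Cbb^a\otimes\Cbb^b\otimes\Cbb^c$. It is standard that a problem with $p$ parties reduces to a chain of problems with three parties, but the intermediate spaces then have exponential dimension. Theorem \ref{th:cara} allows us to take them of dimension $d$.

\begin{prop}\label{prop:chain}
A target $\xi$ belongs to $\Delta(V)$ if and only if there exist $\nu^0,\dots,\nu^p\in\Rbb^d$, with $\nu^0=\nu^p=(1,0,\dots,0)$, such that
$$
(\nu^{i-1},\xi^i,\nu^i)\in\Kron(d,d_i,d),\qquad i=1,\dots,p .
$$
\end{prop}

\begin{proof}
If $\xi\in\Delta(V)$, Theorem \ref{th:cara} gives a vector $v$ with $\Phi(v)=\xi$ that is a sum of at most $\sum(d_i-1)+1\leq d$ decomposable tensors. The reduced state of $v$ on the first $i$ factors then has rank at most $d$. Let $\nu^i$ be its spectrum. Grouping the factors that come before and after the $i$-th one, we obtain the required triples.

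Conversely, we construct by induction a unit vector of
$$
\Cbb^{d_1}\otimes\cdots\otimes\Cbb^{d_i}\otimes\Cbb^d
$$
whose reduced states have spectra $\xi^1,\dots,\xi^i,\nu^i$. Suppose that this is done for $i-1$, and let $\psi\in\Cbb^d\otimes\Cbb^{d_i}\otimes\Cbb^d$ realize the $i$-th triple. The Schmidt decomposition of $\psi$ gives a state on $\Cbb^{d_i}\otimes\Cbb^d$ with spectrum $\nu^{i-1}$, whose two reduced states have spectra $\xi^i$ and $\nu^i$.

In the vector constructed so far, the reduced state on the last factor also has spectrum $\nu^{i-1}$. An isometry from its support into $\Cbb^{d_i}\otimes\Cbb^d$ carries it to the previous state. Applying this isometry does not change the other reduced states, and it gives the vector for $i$. For $i=p$, the last factor splits off.
\end{proof}

We can now finish the proof of Theorem \ref{th:exact}. It is proved in \cite{BCMW} that membership in $\Kron(a,b,c)$ is in $\NP$, with $a,b,c$ in unary and the point in binary, and that these polytopes are defined by inequalities of polynomial bit size.

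If $\xi\in\Delta(V)$, the families $(\nu^i)$ of Proposition \ref{prop:chain} form a non-empty polytope, whose vertices therefore have polynomial size. One such vertex, together with the $p$ certificates for its triples, certifies that $\xi\in\Delta(V)$. \qed

\section{Appendix}

We explain here how to compute in the representations (\ref{eq:class}) without writing down a basis of $V$. The action of $K_\Cbb$ extends to all $p$-tuples of square matrices. It is polynomial of degree $N$, and it is compatible with adjoints.

\begin{lem}\label{lem:compute}
The following operations can be performed exactly on presentations, in time polynomial in $d$, $N$ and the size of the data.
\begin{enumerate}
\item Computing $\langle v,v'\rangle$.
\item Computing $gv$ for a tuple $g$ of matrices over $\Qbb[i]$, and $Xv$ for $X\in\ggot$ with entries in $\Qbb[i]$. In particular, one can compute $\Phi(v)$.
\end{enumerate}
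Let $\gamma\in q^{-1}\Zbb^d$, $c'\in\Qbb$ and $E=V^{\gamma<c'}$. If the time is also allowed to be polynomial in $q\|\gamma\|$, the same holds for the following operations.
\begin{enumerate}
\setcounter{enumi}{2}
\item Computing $\pi_Ev$.
\item Finding either a basis of $E$ with at most $m$ elements, or $m+1$ linearly independent vectors of $E$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\det_k$ denote the leading principal minor of order $k$. We have
$$
\langle gv_\lambda,g'v_\lambda\rangle=\prod_{i=1}^p\prod_{k=1}^{d_i}{\det}_k\big((g_i')^*g_i\big)^{\lambda^i_k-\lambda^i_{k+1}},
$$
which settles the first point.

For the second point, applying $g$ amounts to multiplying matrices. Next, let $1+rX$ act on $V$ through the polynomial action above. The map $r\mapsto(1+rX)\cdot v$ is a polynomial of degree at most $N$, and its linear coefficient is $Xv$. Interpolation at $r=0,\dots,N$ gives a presentation of $Xv$.

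For the third point, the eigenvalues of $q\gamma$ on $V$ are integers of absolute value at most $H=\lceil Nq\|\gamma\|\rceil$. For $z\in\Cbb^*$, let $z^{q\gamma}\in T_\Cbb$ be the diagonal matrix with entries $z^{q\gamma_j}$. The map $z\mapsto z^H\,(z^{q\gamma}\cdot v)$ is a polynomial of degree at most $2H$, and its coefficients are the components of $v$ in the eigenspaces of $\gamma$. Interpolation at $z=1,\dots,2H+1$ gives a presentation of $\pi_Ev$.

For the last point, we reorder the basis of each $\Cbb^{d_i}$ so that $\gamma$ becomes dominant. Let $X_1,X_2,\dots$ be the elementary matrices of the simple roots for the new order, and let $n_a=\exp X_a=1+X_a$. Let $u_0$ be a lowest weight vector for the new order; it is the image of $v_\lambda$ under a tuple of permutation matrices. The subspace $E^\perp$ is stable under every $n_a$.

If $u_0\notin E$, then $E=0$. Otherwise, we maintain a list of words $g_1=1,g_2,\dots,g_l$ in the $n_a$ such that the vectors $y_j=\pi_E(g_ju_0)$ are linearly independent. Whenever some $\pi_E(n_ag_ju_0)$ lies outside their span, we append $n_ag_j$ to the list. This is tested with a Gram determinant, using the first and third points. We stop when $l=m+1$, or when nothing can be appended.

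In the latter case, the subspace ${\rm span}(y_j)+E^\perp$ contains $u_0$ and is stable under the unipotent operators $n_a$. It is then stable under their logarithms $X_a$, so it is equal to $V$. Hence the $y_j$ form a basis of $E$. All words have length at most $m$, so their matrices have entries of polynomial size.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} M. Altunbulak and A. Klyachko, \emph{The Pauli principle revisited}, Comm. Math. Phys. {\bf 282} (2008), 287--322.

\bibitem{BD} R. E. Borland and K. Dennis, \emph{The conditions on the one-matrix for three-body fermion wavefunctions with one-rank equal to six}, J. Phys. B {\bf 5} (1972), 7--15.

\bibitem{BDR} M. Bulois, R. Denis and N. Ressayre, \emph{An algorithm to compute the Kronecker cone and other moment cones}, arXiv:2505.08812.

\bibitem{BCMW} P. B\"urgisser, M. Christandl, K. D. Mulmuley and M. Walter, \emph{Membership in moment polytopes is in NP and coNP}, SIAM J. Comput. {\bf 46} (2017), 972--991.

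\bibitem{BFG18} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson, \emph{Efficient algorithms for tensor scaling, quantum marginals, and moment polytopes}, FOCS 2018, 883--897.

\bibitem{BFG19} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson, \emph{Towards a theory of non-commutative optimization: geodesic 1st and 2nd order methods for moment maps and polytopes}, FOCS 2019, 845--861.

\bibitem{Coleman} A. J. Coleman, \emph{Structure of fermion density matrices}, Rev. Modern Phys. {\bf 35} (1963), 668--686.

\bibitem{DSW} M. L. Do\u{g}an, K. Sakabe and M. Walter, \emph{Convex optimization on moment polytopes: Hadamard mirror descent and efficient algorithms for quantum functionals and other tensor parameters}, arXiv:2609.06633.

\bibitem{GVL} G. H. Golub and C. F. Van Loan, \emph{Matrix computations}, 4th ed., Johns Hopkins University Press, 2013.

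\bibitem{Kirwan} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Math. Notes {\bf 31}, Princeton University Press, 1984.

\bibitem{Kirwan-conv} F. Kirwan, \emph{Convexity properties of the moment mapping III}, Invent. Math. {\bf 77} (1984), 547--552.

\bibitem{Klyachko} A. Klyachko, \emph{Quantum marginal problem and $N$-representability}, J. Phys. Conf. Ser. {\bf 36} (2006), 72--86.

\bibitem{LCV} Y.-K. Liu, M. Christandl and F. Verstraete, \emph{Quantum computational complexity of the $N$-representability problem: QMA complete}, Phys. Rev. Lett. {\bf 98} (2007), 110503.

\bibitem{MT} T. Maci\k{a}\.{z}ek and V. Tsanov, \emph{Quantum marginals from pure doubly excited states}, J. Phys. A {\bf 50} (2017), 465304.

\bibitem{Ness} L. Ness, \emph{A stratification of the null cone via the moment map}, with an appendix by D. Mumford, Amer. J. Math. {\bf 106} (1984), 1281--1329.

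\bibitem{NP} Y. Nesterov and B. T. Polyak, \emph{Cubic regularization of Newton method and its global performance}, Math. Program. {\bf 108} (2006), 177--205.

\bibitem{Paradan} P.-E. Paradan, \emph{Ressayre's pairs in the K\"ahler setting}, arXiv preprint, December 2019.

\bibitem{Ressayre} N. Ressayre, \emph{Geometric invariant theory and the generalized eigenvalue problem}, Invent. Math. {\bf 180} (2010), 389--441.

\bibitem{Rosenlicht} M. Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. {\bf 78} (1956), 401--443.

\bibitem{Schrijver} A. Schrijver, \emph{Theory of linear and integer programming}, Wiley, 1986.

\bibitem{VW} M. Vergne and M. Walter, \emph{Inequalities for moment cones of finite-dimensional representations}, J. Symplectic Geom. {\bf 15} (2017), 1209--1250.

\bibitem{WDGC} M. Walter, B. Doran, D. Gross and M. Christandl, \emph{Entanglement polytopes: multiparticle entanglement from single-particle information}, Science {\bf 340} (2013), 1205--1208.

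\end{thebibliography}

\end{document}
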